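\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\hh}{\mathrm{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\JJ}{\mathfrak{J}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\strict}{\;\substack{\textstyle\Rightarrow\\ \textstyle\nLeftarrow}\;}
\newcommand{\fact}[2]{\par\medskip\noindent\textbf{(#1): #2.}\ }
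\DeclareMathOperator{\coprof}{coprof}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Quasi-complete intersections are not adequate]{Quasi-complete intersection homomorphisms are not adequate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cohen-Macaulay property does not descend along quasi-complete intersection homomorphisms, disproving a conjecture of Avramov, Henriques and \c Sega. We find the exact range of the drop in the Cohen-Macaulay defect, and realize every value by an artinian quotient of a local domain essentially of finite type over a field. In particular, a ring which is not Cohen-Macaulay can have a nonzero module of finite length and finite G-dimension. We also prove that the feebly complete intersection homomorphisms of Alvite and Majadas preserve the defect, with no finiteness hypothesis.
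\end{abstract}

\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

We are interested in which local homomorphisms $f\colon (A,\m,k)\to(B,\mathfrak n,l)$ of noetherian local rings force $A$ and $B$ to have the same kind of singularity. Following Alvite and Majadas \cite{AM}, a class $\mathcal C$ of such maps is \emph{ci-adequate} when:
\begin{enumerate}
\item[(i)] of the assertions ``$A$ is complete intersection'', ``$B$ is complete intersection'' and ``$f\in\mathcal C$'', no two hold without the third;
\item[(ii)] the Gorenstein property ascends and descends along every $f\in\mathcal C$;
\item[(iii)] so does the Cohen-Macaulay property.
\end{enumerate}

The \emph{complete intersection} (\emph{ci}) homomorphisms, those with $\HH_n(A,B,l)=0$ for $n\geq2$, are too few to satisfy (i). The natural candidate is the class of \emph{quasi-complete intersection} (\emph{qci}) homomorphisms, for which the vanishing is required only for $n\geq3$. It satisfies (i), (ii) and the ascent in (iii) \cite{GS,AHS}. The descent in (iii) amounts to \cite[Conjecture 4.2]{AHS}, which predicts that $\grade I=\dim A-\dim B$ whenever $A\to B=A/I$ is \emph{qci}. In terms of the Cohen-Macaulay defect $\coprof=\dim-\depth$, the prediction is that $\coprof A=\coprof B$. It is known for principal ideals, for graded rings and in finite complete intersection dimension \cite[Theorem 4.1]{AHS}.

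To get around this conjecture, three intermediate classes were introduced in \cite{AM}, called \emph{rci}, \emph{fci} and \emph{mci}. The classes \emph{rci} and \emph{mci} were shown to be ci-adequate. For \emph{fci} homomorphisms, the descent in (iii) was obtained only when $f$ is essentially of finite type. Whether \emph{mci} and \emph{qci} coincide was left open. We settle both points. Put $\hh(f)=\dim_l\HH_2(A,B,l)$.

\begin{thmA}
If $f$ is qci, then
\[0\leq\coprof A-\coprof B\leq\max\{\hh(f)-1,\,0\},\]
and every value in this range occurs. More precisely, let $k$ be an algebraically closed field and let $h>e\geq0$ be integers. There is a surjective qci homomorphism $f\colon A\to B$ with $\hh(f)=h$ such that $B$ is artinian and $A$ is a domain of dimension $e+1$ and depth $1$, essentially of finite type over $k$.
\end{thmA}

Thus the conjecture is false, already for two-dimensional domains, and the \emph{qci} class is not ci-adequate. The same rings give negative answers to two questions on Gorenstein dimensions \cite[Questions 1.31 and 3.26]{CFH}, the second of which is the Gorenstein injective form of Bass' conjecture; see Corollary \ref{gdim}, and \cite{Tak,DMTT} for positive cases.

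\begin{thmB}
Every fci homomorphism is mci. Hence $\coprof A=\coprof B$ for every fci homomorphism, and the fci class is ci-adequate.
\end{thmB}

The five classes therefore form a chain (Proposition \ref{chain}):
\[ ci\strict rci\;\Rightarrow\; fci\strict mci\strict qci. \]

Kustin and \c Sega \cite{KS} showed that every \emph{qci} ideal comes by base change from a generic one, defined by two nested regular sequences. We construct our rings as finite algebras of finite projective dimension over such a generic ring. They violate the dimension inequality of Peskine and Szpiro \cite{PS}. The first counterexample to that inequality is due to Ma \cite{Ma}, and KC \cite{KC} has given Gorenstein ones; both obtain modules by patching over fibre products. We need an \emph{algebra} over a specific \emph{complete intersection}, and our construction is different. It starts from the extension theorem of Thomason and Trobaugh \cite{TT}, combined with Koszul complexes in the manner of Roberts and Srinivas \cite{RS}.

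Theorem B is proved in \S\ref{secFCI}. The algebras are built in \S\ref{secALG}, and Theorem A is deduced in \S\ref{secQCI}.

\section{Preliminaries}

Rings are commutative, and local rings are noetherian unless we say otherwise. We write $\HH_n(A,B,M)$ for Andr\'e-Quillen homology. The following results will be quoted by their labels.

\fact{1DG}{Degree one} \cite[6.1, 6.3]{An} If $B=A/I$, then $\HH_0(A,B,M)=0$ and $\HH_1(A,B,M)=I\otimes_AM$.

\fact{BC}{Base change} \cite[4.54]{An} If $\Tor_i^A(B,C)=0$ for $i>0$, then $\HH_n(A,B,M)=\HH_n(C,B\otimes_AC,M)$ for all $n$ and all $B\otimes_AC$-modules $M$.

\fact{JZ}{Jacobi-Zariski sequence} \cite[5.1]{An} Homomorphisms $A\to B\to C$ give a natural long exact sequence
\[\cdots\to\HH_n(A,B,M)\to\HH_n(A,C,M)\to\HH_n(B,C,M)\to\HH_{n-1}(A,B,M)\to\cdots\]

\fact{RS}{Regular sequences} \cite[6.25]{An} An ideal $I$ of a local ring $(A,\m,k)$ is generated by a regular sequence if and only if $\HH_2(A,A/I,k)=0$. In that case $\HH_n(A,A/I,-)=0$ for all $n\geq2$.

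\fact{C}{Completion} \cite[10.18]{An} For a local homomorphism, $\HH_n(A,B,l)=\HH_n(\widehat A,\widehat B,l)$.

\fact{CF}{Cohen factorizations} \cite[Theorem 1.1]{AFH}, \cite[Lemma 1.7]{Av} The map $A\to\widehat B$ factors as $A\to R\to\widehat B$, where $R$ is complete local, $A\to R$ is flat with regular closed fibre, and $R\to\widehat B$ is surjective. For any such factorization $\coprof R=\coprof A$, and the natural map $\HH_n(A,B,l)\to\HH_n(R,\widehat B,l)$ is bijective for $n\geq2$.

\fact{K}{Koszul homology} \cite[Corollary 3$'$]{BMR}, \cite[15.12]{An}, \cite[1.2, 2.5, 4.1]{AHS} Let $f\colon A\to B=A/I$ be \emph{qci}, with $I$ minimally generated by $c$ elements. Their Koszul homology is the exterior algebra of a free $B$-module of rank $\hh(f)$, and
\[\grade I=c-\hh(f)=\depth A-\depth B.\]
Moreover, $\Ext^n_A(B,A)$ is isomorphic to $B$ for $n=\grade I$ and vanishes otherwise.

\fact{Ac}{Acyclicity lemma} \cite[I.1.8]{PS} Let $0\to L_s\to\dots\to L_0\to0$ be a complex of finite free modules over a local ring of depth at least $s$. If its homology has finite length, then it vanishes in positive degrees.

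\fact{TT}{Extension of perfect complexes} \cite[5.2.2(a)]{TT} Let $U$ be an open subset of a noetherian scheme $Z$. A perfect complex on $U$ is isomorphic to the restriction of a perfect complex on $Z$ if and only if its class lies in the image of $K_0(Z)\to K_0(U)$.

\medskip
Let $f$ be \emph{qci}, take a Cohen factorization, and let $c$ be the minimal number of generators of $\ker(R\to\widehat B)$. By (CF) and (K), the invariant $\dd(f)$ of \cite[\S3]{AM} satisfies
\begin{equation}\label{defect}
\dd(f):=\hh(f)-c+\dim R-\dim B=\coprof A-\coprof B.
\end{equation}
It is nonnegative, because the grade of an ideal is at most its height. A homomorphism is \emph{moderately complete intersection} (\emph{mci}) if it is \emph{qci} and $\dd(f)=0$.

\section{Feebly complete intersection homomorphisms}\label{secFCI}

\begin{defn}[{\cite[Definition 2.1]{AM}}]\label{defFCI}
The map $f$ is \emph{feebly complete intersection} (\emph{fci}) if there are local homomorphisms $A\to A'\leftarrow Q$, the first one flat, and a maximal ideal of $B'=B\otimes_AA'$ lying over those of $B$ and $A'$, whose residue field $l'$ satisfies
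\[\HH_n(Q,A',l')=0=\HH_n(Q,B',l')\qquad(n\geq2).\]
\end{defn}

Such a map is \emph{qci}, and $Q\to A'$ can be taken surjective \cite[Proposition 2.2, Lemma 2.6]{AM}. The finiteness hypothesis in \cite[Theorem 2.10]{AM} serves to make $B'$ noetherian. We replace the dimension theory of $B'$ by a count of generators.

\begin{thm}\label{fcimci}
If $f$ is fci, then $\dd(f)=0$.
\end{thm}

\begin{proof}
Take the data of Definition \ref{defFCI} with $Q\to A'$ surjective. By (RS), its kernel is generated by a regular sequence $s=s_1,\dots,s_\sigma$. By (JZ), the connecting map
\[\partial\colon\HH_2(A',B',l')\to\HH_1(Q,A',l')\cong (l')^{\sigma}\]
is injective.

\emph{Step 1: a flat $Q$-algebra.} Write $\widehat A$ as a quotient of a power series ring $P$ over a Cohen ring (a field in residue characteristic zero). The map $P\to\widehat{A'}$ lifts to a local homomorphism $P\to\widehat Q$ by \cite[$0_{\rm IV}$.19.8.6(i)]{EGA}. Choose a Cohen factorization $P\to S\to\widehat B$ and put $R=S\otimes_P\widehat A$. Then $A\to R\to\widehat B$ is a Cohen factorization of $f$. Let $I=\ker(R\to\widehat B)$ be minimally generated by $c$ elements, and put $h=\hh(f)$.

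The maps $S\to l'$ and $\widehat Q\to l'$ agree on $P$. Let $\Theta$ be the localization of $S\otimes_P\widehat Q$ at the kernel of the induced map to $l'$. This local ring is flat over $Q$, but need not be noetherian. The ring $\overline\Theta=\Theta/s\Theta$ is a localization of $R\otimes_{\widehat A}\widehat{A'}$, so it is flat over $R$. Let $J\subseteq\Theta$ be the preimage of $I\overline\Theta$; it is finitely generated.

\emph{Step 2: $J$ is generated by $\sigma-h+c$ elements.} The sequence $Q\to A'\to B'$ maps to $\Theta\to\overline\Theta\to\Theta/J$. In the commutative square
\begin{center}
\begin{tikzcd}
\HH_2(A,B,l')\arrow[r]\arrow[d]&\HH_2(A',B',l')\arrow[d]\\
\HH_2(R,\widehat B,l')\arrow[r]&\HH_2(\overline\Theta,\Theta/J,l')
\end{tikzcd}
\end{center}
the horizontal maps are bijective by (BC) and the left one by (CF), so the right one is bijective too. The map $\HH_1(Q,A',l')\to\HH_1(\Theta,\overline\Theta,l')$ is bijective by (BC). By naturality, the injectivity of $\partial$ passes to the connecting map of $\Theta\to\overline\Theta\to\Theta/J$. Hence (JZ) and (1DG) give an exact sequence
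\[0\to (l')^{h}\to (l')^{\sigma}\to J\otimes_\Theta l'\to (l')^{c}\to0,\]
and Nakayama's lemma applies.

\emph{Step 3: a lower bound.} Let $v_1,\dots,v_n\in S$ lift a regular system of parameters of $S/\m_PS$, so that $n=\dim R-\dim A$. Sending $V_i$ to $v_i$ defines a local homomorphism $P[V]_{(\m_P,V)}\to S$, which is flat by the fibre criterion. By base change, $Q_1=\widehat Q[V]_{(\m_Q,V)}\to\Theta$ is flat and local. The maximal ideal of $Q_1$ generates $\mathfrak M=\m_Q\Theta+\m_S\Theta$. Since $Q_1$ is noetherian, its top local cohomology is nonzero. Therefore the \v Cech cohomology of $\Theta$ with respect to $\mathfrak M$ is nonzero in degree
\[\dim Q_1=\sigma+\dim A'+\dim R-\dim A.\]
So every finitely generated ideal with the same radical as $\mathfrak M$ needs at least this many generators.

Adjoin to $J$ lifts of systems of parameters of $\widehat B$ and of $A'/\m A'$. Modulo the resulting ideal, $\m_S$ is nilpotent; hence so is $\m$, and hence so is $\m_Q$. This ideal thus has the same radical as $\mathfrak M$, and Step 2 gives
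\[(\sigma-h+c)+\dim B+(\dim A'-\dim A)\;\geq\;\sigma+\dim A'+\dim R-\dim A.\]
By \eqref{defect}, this says that $\dd(f)\leq0$.
\end{proof}

Theorem B follows, since \emph{fci} homomorphisms satisfy conditions (i) and (ii) of the introduction by \cite[Theorems 2.5 and 2.10]{AM}.

\section{Algebras of finite projective dimension}\label{secALG}

Fix an algebraically closed field $k$ and an integer $h\geq1$. Let $x=(x_0,\dots,x_h)^{t}$ be a column of variables, and let $a$ be an $h\times(h+1)$ matrix of variables with rows $a_1,\dots,a_h$. Put
\[S=k[x,a]/(a_1x,\dots,a_hx),\qquad \XX=\{(x,a):ax=0\}.\]
In this section $(R,\m)$ is the localization of $S$ at the origin, and $U$ is its punctured spectrum.

Let $G$ be the group of linear automorphisms of $\XX$ generated by
\[(x,a)\mapsto(\omega x,\,a\omega^{-1})\qquad\text{and}\qquad(x,(a_i)_i)\mapsto(x,(a_i+x^{t}\Sigma_i)_i),\]
where $\omega\in\mathrm{GL}_{h+1}(k)$ and the $\Sigma_i$ are alternating matrices. It acts on $R$. Twisting a module by an element of $G$ does not change its projective dimension, nor the powers of $\m$ which annihilate it.

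\begin{defn}
For $1\leq d\leq h+1$, a \emph{$d$-plane} is a linear map $\lambda\colon k^d\to\XX$ whose $x$-component is injective. Let $p,q_1,\dots,q_{d-1}$ be the coordinates on $k^d$, and let $T=k[p,q]_{(p,q)}$. A $d$-plane induces a surjection $R\to T$, and we denote the resulting $R$-algebra by $T_\lambda$.
\end{defn}

Note that $T_\lambda/(x)T_\lambda=k$.

\begin{lem}\label{geometry}
\leavevmode
\begin{enumerate}
\item[(i)] $R$ is a complete intersection of dimension $h^2+h+1$, and it is regular at the primes not containing $(x)$.
\item[(ii)] $G$ acts transitively on the $d$-planes.
\item[(iii)] For each $n\geq1$ there is an ideal $\fa\subset R$, generated by a regular sequence of forms of degree $n$, which is the ideal of a union of distinct lines $kP_1,\dots,kP_\delta\subset\XX$ with $x_0(P_i)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The locus $x\neq0$ is a vector bundle of rank $h^2$ over $k^{h+1}\setminus\{0\}$. The locus $x=0$ has dimension $h^2+h$. So $\XX$ has codimension $h$.

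(ii) Write $\lambda(y)=(\xi(y),\alpha(y))$. Acting by some $\omega$, we may assume that $\xi$ is the inclusion of the first $d$ coordinates. Since $\alpha_i(y)\xi(y)=0$ for all $y$, the $d\times(h+1)$ matrix of $\alpha_i$ has an alternating left $d\times d$ block. It thus consists of the first $d$ rows of an alternating matrix $\Sigma_i$. The matrices $-\Sigma_i$ carry $\lambda$ to $(\xi,0)$.

(iii) The open subset $x_0\neq0$ of $\operatorname{Proj}S$ is smooth, and its complement has smaller dimension. By Bertini's theorem, $h^2+h$ general forms of degree $n$ cut out a finite reduced set of points in it. As $S$ is Cohen-Macaulay, they form a regular sequence. The quotient is Cohen-Macaulay and generically reduced, hence reduced.
\end{proof}

We call a morphism in the bounded derived category of finite $R$-modules a \emph{stable isomorphism} if its cone is perfect. These are the morphisms which become invertible modulo perfect complexes, so they satisfy the two-out-of-three property and the five lemma.

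\begin{lem}\label{stable}
Let $M$ be one of the following $R$-modules:
\begin{enumerate}
\item[(a)] the quotient of $T_\lambda$ by a regular sequence of $T$, possibly empty, where $\lambda$ is a $d$-plane with $d\leq h$;
\item[(b)] the ideal of a $1$-plane.
\end{enumerate}
Then there is a homomorphism $M\to W$, with $W$ of finite length, which is a stable isomorphism.
\end{lem}

\begin{proof}
By Lemma \ref{geometry}(i), a finite module supported on a plane is perfect on $U$. By Lemma \ref{geometry}(ii), the plane in (a) extends to a $(d+1)$-plane. So in case (a), $M$ is the cokernel of an injective endomorphism of a module supported on a plane, and its class in $K_0(U)$ is zero. It follows that in case (b) the class of $M$ is that of $\mathcal O_U$. In both cases (TT) gives a perfect complex $F$ over $R$ with $F|_U\cong M|_U$.

Let $\fs_n$ be generated by the $n$-th powers of a system of parameters of $R$, and put $K_n=R/\fs_n$. Both $\fs_n$ and $K_n$ have finite projective dimension. Since
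\[\Hom_{D(U)}(F|_U,M|_U)=\varinjlim_n\Hom_{D(R)}(F\otimes^{\mathbf L}_R\fs_n,M),\]
the isomorphism on $U$ comes from a morphism $F\otimes_R^{\mathbf L}\fs_n\to M$. Passing to its cone, we get a stable isomorphism $M\to Y$, where $Y$ has homology of finite length.

Let $\HH_i(Y)$ be the lowest nonzero homology module. Since $\varinjlim_n\Hom(K_n[i],Y)=\HH_i(\mathbf R\Gamma_\m Y)=\HH_i(Y)$, some morphism $K_n^{\mu}[i]\to Y$ is surjective on $\HH_i$. Replacing $Y$ by its cone kills $\HH_i$ and otherwise changes only $\HH_{i+1}$. After finitely many steps, $Y=W[j]$ with $W$ of finite length and $j\geq0$.

Suppose that $j>0$. As $R$ is Gorenstein, the injective hull of $k$ is an increasing union of copies of the $K_n$. Hence there is an embedding $W\subseteq K_n^{\mu}$ under which the class of $M\to W[j]$ maps to zero in $\Ext^j_R(M,K_n^{\mu})$. Then $M\to W[j]$ factors through the stable isomorphism $(K_n^{\mu}/W)[j-1]\to W[j]$. This lowers $j$ by one, and we repeat until $j=0$.
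\end{proof}

If the map in Lemma \ref{stable} were surjective, its kernel would have finite projective dimension. We will make such a map surjective by adding complete intersection curves to its source. The point is that a fixed union of planes contains arbitrarily many of these curves.

\begin{prop}\label{lattice}
Let $2\leq d\leq h$. There are $d$-planes $\lambda_1,\dots,\lambda_\delta$ with the following property. Put
\[\Lambda=T_{\lambda_1}\times\dots\times T_{\lambda_\delta},\qquad \ii=(q_1,\dots,q_{d-1})T\times T\times\dots\times T.\]
Then there is an $R$-submodule $X\subseteq\ii\cap\m\Lambda$ such that:
\begin{enumerate}
\item[(i)] $\pd_RX<\infty$;
\item[(ii)] $\ii\cap\m^n\Lambda\subseteq X$ for some $n\geq 1$;
\item[(iii)] $X\cdot X\subseteq X$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a uniform exponent.} We choose recursively finite sets $\Gamma_1,\dots,\Gamma_{d-1}\subset k$ containing $0$, and put
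\[\Pi_j=\prod_{s\in\Gamma_j}(q_j-sp).\]
These forms are a regular sequence in $T$. Suppose that $\Gamma_1,\dots,\Gamma_{j-1}$ have been chosen. By Lemmas \ref{stable} and \ref{geometry}(ii), there is an $r_j\geq1$ such that every $d$-plane $\lambda$ admits a stable isomorphism
\[\varphi_{\lambda,j}\colon T_\lambda/(\Pi_1,\dots,\Pi_{j-1})\to W_{\lambda,j},\qquad\m^{r_j}W_{\lambda,j}=0.\]
Choose $\Gamma_j$ with $|\Gamma_j|\geq\max\{r_1,\dots,r_j\}$. The maps $\varphi_{\lambda,j}$ and their targets do not depend on the last set $\Gamma_{d-1}$, which we will enlarge in Step 3.

Likewise, there is an $r_0$ such that the ideal of every $1$-plane has a stable isomorphism to a module killed by $\m^{r_0}$. Put $r=\max\{r_0,\dots,r_{d-1}\}$.

Let $\JJ=(\Pi_1,\dots,\Pi_{d-1})\subset T$. Each $\varphi_{\lambda,j}$ kills the image of $\JJ$, because $\Pi_iT\subseteq\m^{r_j}T_\lambda$ for $i\geq j$. Since $\JJ/\JJ^2$ is free over $T/\JJ$ on the $\Pi_j$, the formula
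\[\varphi_\lambda\Bigl(\sum_j\Pi_j\alpha_j\Bigr)=\bigl(\varphi_{\lambda,j}(\alpha_j)\bigr)_j\]
defines an $R$-linear map $\varphi_\lambda\colon\JJ T_\lambda\to\bigoplus_jW_{\lambda,j}$ which vanishes on $\JJ^2$. Filter its source by the ideals $(\Pi_1,\dots,\Pi_j)$ and its target by the partial sums. The maps induced on the successive quotients are the $\varphi_{\lambda,j}$. Hence $\varphi_\lambda$ is a stable isomorphism.

\emph{Step 2: the planes.} Take $\fa$ and $P_1,\dots,P_\delta$ as in Lemma \ref{geometry}(iii), in degree $r+1$. Let $\mathbf e_0,\dots,\mathbf e_h$ be the standard basis of $k^{h+1}$, and put
\[\nu_j(x,a)=(x_0\mathbf e_j,\,-a\mathbf e_j\mathbf e_0^{t})\qquad(1\leq j\leq d-1).\]
For $v\in k^{d-1}$, the map $u_v=\mathrm{id}+\sum_jv_j\nu_j$ is the element of $G$ given by $\omega=1+\sum_jv_j\mathbf e_j\mathbf e_0^{t}$. Define
\[\lambda_i(p,q)=pP_i+\sum_jq_j\nu_j(P_i).\]
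Since $\lambda_i(p,pv)=p\,u_v(P_i)$, the image of $\lambda_i$ lies in $\XX$. Its $x$-component is $p\,x(P_i)+\sum_jq_j\mathbf e_j$, which is injective because $x_0(P_i)=1$. So the $\lambda_i$ are $d$-planes, and $x_0$ acts on $\Lambda$ as $p$.

Put $\overline\Lambda=(k[p]_{(p)})^{\delta}$, and let $\rho_v\colon\Lambda\to\overline\Lambda$ be the substitution $q=pv$. The kernel $\fa_v$ of the composite $R\to\Lambda\to\overline\Lambda$ is the ideal of the lines $k\,u_v(P_i)$. It is a translate of $\fa_0=\fa$, so
\[\fa_v\subseteq\m^{r+1}\qquad\text{and}\qquad\pd_R R/\fa_v<\infty.\]
The image of this composite is independent of $v$. It has finite colength, since the lines are distinct, so it contains $p^{\gamma}\overline\Lambda$ for some $\gamma\geq0$.

Let $\fp\subset R$ be the ideal of the line $kP_1$, so that $\Lambda/\ii=R/\fp$. Choose a stable isomorphism $\varphi_0\colon\fp\to W_0$ with $\m^rW_0=0$. As $\fp$ is generated by linear forms, $\fa\subseteq\m^r\fp$. Thus $\varphi_0$ induces a map $\fp/\fa\to W_0$, which is a stable isomorphism because $\pd_R\fa<\infty$. Finally, put
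\[\varphi=\bigoplus_i\varphi_{\lambda_i}\colon\JJ\Lambda\to W'=\bigoplus_{i,j}W_{\lambda_i,j},\qquad W=W'\oplus W_0.\]
The module $W$ has finite length and is killed by $\m^r$.

\emph{Step 3: the module $X$.} Put $\Gamma=\Gamma_1\times\dots\times\Gamma_{d-1}$ and $\sigma=\sum_j(|\Gamma_j|-1)$. Neither $\gamma$ nor $W$ depends on $\Gamma_{d-1}$. So we can take this set large enough that $\sigma\geq\gamma$ and that $W$ has a generating family $(w_v)$ indexed by $\Gamma\setminus\{0\}$.

The element $p$ is regular on $T/\JJ$, and this ring becomes reduced on inverting $p$. So $\JJ$ is the ideal of the lines $q=pv$ with $v\in\Gamma$, that is,
\[\JJ\Lambda=\bigcap_{v\in\Gamma}\ker\rho_v.\]
For $v\in\Gamma$ consider the form of degree $\sigma+r$
\[\varepsilon_v=p^r\prod_j\frac{\Pi_j}{q_j-v_jp},\]
embedded diagonally in $\Lambda$. Then $\rho_v(\varepsilon_v)$ is a nonzero scalar multiple of $p^{\sigma+r}$, and $\rho_{v'}(\varepsilon_v)=0$ for all other $v'\in\Gamma$. Hence, for $\beta_v\in R$, the sum $\sum_v\beta_v\varepsilon_v$ lies in $\JJ\Lambda$ if and only if $\beta_v\in\fa_v$ for all $v$. Define
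\[X_1=\JJ\Lambda+\fp\,\varepsilon_0,\qquad X_0=X_1+\sum_{v\neq0}R\,\varepsilon_v.\]
Then $X_0\subseteq\ii\cap\m\Lambda$, and
\[X_1/\JJ\Lambda\cong\fp/\fa,\qquad X_0/X_1\cong\bigoplus_{v\neq0}R/\fa_v.\]

We define $\Phi\colon X_0\to W$, for $\alpha\in\JJ\Lambda$, $\beta_0\in\fp$ and $\beta_v\in R$, by
\[\Phi\Bigl(\alpha+\sum_{v\in\Gamma}\beta_v\varepsilon_v\Bigr)=\varphi(\alpha)+\varphi_0(\beta_0)+\sum_{v\neq0}\beta_vw_v.\]
To see that $\Phi$ is well defined, suppose that its argument is zero. Then $\beta_v\in\fa_v$ for all $v$, so the last two terms vanish. Moreover, each $\beta_v\varepsilon_v/p^r$ lies in $\JJ\Lambda$. Thus $\alpha\in x_0^r\JJ\Lambda$, and $\varphi(\alpha)=0$. Put $X=\ker\Phi$.

\emph{Step 4: verification.} (i) The restriction of $\Phi$ to $X_1$ induces the stable isomorphisms $\JJ\Lambda\to W'$ and $X_1/\JJ\Lambda\to W_0$, so it is a stable isomorphism. Since $X_0/X_1$ has finite projective dimension, $\Phi$ is a stable isomorphism as well. It is surjective, so its cone is $X[1]$. Hence $\pd_RX<\infty$.

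(ii) Let $\alpha\in\ii\cap\m^{\sigma+r+\gamma}\Lambda$. By the choice of $\gamma$, for each $v\in\Gamma$ there is a $\beta_v\in R$ with $\rho_v(\beta_v\varepsilon_v)=\rho_v(\alpha)$. As $\alpha\in\ii$, we have $\beta_0\in\fp$. The difference $\alpha-\sum_v\beta_v\varepsilon_v$ lies in $\JJ\Lambda$, so $\alpha\in X_0$. For $n=\sigma+2r+\gamma$ we conclude that
\[\ii\cap\m^n\Lambda=\m^r(\ii\cap\m^{n-r}\Lambda)\subseteq\m^rX_0\subseteq X.\]

(iii) We have $X\subseteq\JJ\Lambda+(\ii\cap\m^{\sigma+r}\Lambda)$. Therefore
\[X\cdot X\subseteq\JJ^2\Lambda+\m^r\JJ\Lambda+(\ii\cap\m^{2\sigma+2r}\Lambda).\]
The first two summands are killed by $\varphi$. The third lies in $X$ by (ii), because $\sigma\geq\gamma$.
\end{proof}

It remains to adjoin a unit element to $X$ without losing finite projective dimension.

\begin{thm}\label{algebra}
Let $1\leq d\leq h$. There is a finite product $\widetilde\Lambda$ of algebras $T_\lambda$, with each $\lambda$ a $d$-plane, and a local $R$-subalgebra $A\subseteq\widetilde\Lambda$ of finite colength such that $\pd_RA<\infty$.
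\end{thm}

\begin{proof}
For $d=1$, take $A=R/\fa$ with $\fa$ as in Lemma \ref{geometry}(iii). Let $d\geq2$, and take $\Lambda$, $\ii$, $X$ and $n$ from Proposition \ref{lattice}. Lemma \ref{geometry}(iii), in degree $n$, gives a complete intersection ideal $\fb=\fp_1\cap\dots\cap\fp_m\subseteq\m^n$, where the $\fp_t$ are the ideals of distinct $1$-planes.

For each $t$, twist $(\Lambda,\ii,X)$ by an element of $G$ to obtain $(\Lambda_t,\ii_t,X_t)$ with $\Lambda_t/\ii_t=R/\fp_t$. Let $\widetilde\Lambda$, $\widetilde\ii$ and $\widetilde X$ be the respective products over $t$. Since $\widetilde X\cdot\widetilde X\subseteq\widetilde X$, the submodule
\[A=R\cdot1+\widetilde X\]
is an $R$-subalgebra of $\widetilde\Lambda$. It is local, because the local ring $k+\m\widetilde\Lambda$ is an integral extension of it.

If $\beta\in R$ and $\beta\cdot1\in\widetilde X\subseteq\widetilde\ii$, then $\beta\in\bigcap_t\fp_t=\fb$. Conversely, $\fb\cdot1\subseteq\widetilde\ii\cap\m^n\widetilde\Lambda\subseteq\widetilde X$. So there is an exact sequence
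\[0\to\widetilde X\to A\to R/\fb\to0,\]
and $\pd_RA<\infty$. Both $\widetilde\ii/\widetilde X$ and the cokernel of $R/\fb\to\prod_tR/\fp_t$ have finite length. Hence so has $\widetilde\Lambda/A$.
\end{proof}

\section{Quasi-complete intersection homomorphisms}\label{secQCI}

Theorem A is the conjunction of the next two results.

\begin{prop}\label{bound}
If $f$ is qci, then $0\leq\dd(f)\leq\max\{\hh(f)-1,0\}$.
\end{prop}

\begin{proof}
The lower bound was noted after \eqref{defect}. By (CF) we may assume that $f$ is surjective, with kernel minimally generated by $x=x_1,\dots,x_c$. Put $h=\hh(f)$. Since $\dim A-\dim B\leq c$, formula \eqref{defect} gives $\dd(f)\leq h$.

Suppose that equality holds, and let $y$ lift a system of parameters of $B$. Then $x,y$ is a system of parameters of $A$. The Euler characteristic $\chi(x,y;A)$ of its Koszul complex is a multiplicity, so it is positive \cite[Theorem 4.7.6]{BH}. On the other hand, (K) gives
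\[\chi(x,y;A)=\sum_i(-1)^i\chi\bigl(y;\HH_i(x;A)\bigr)=\chi(y;B)\sum_i(-1)^i\binom hi.\]
This forces $h=0$.
\end{proof}

\begin{thm}\label{main}
Let $k$ be an algebraically closed field and let $h>e\geq0$. There is a surjective qci homomorphism $f\colon A\to B$ such that:
\begin{enumerate}
\item[(i)] $A$ is the localization at a maximal ideal of a $k$-subalgebra of finite codimension in $k[z_0,\dots,z_e]$;
\item[(ii)] $B$ is artinian, $\dim A=e+1$ and $\depth A=1$;
\item[(iii)] $\hh(f)=h$, and $\ker f$ is minimally generated by $h+1$ elements.
\end{enumerate}
In particular, $\dd(f)=e$.
\end{thm}

\begin{proof}
Let $(R,\m)$ be the ring of \S\ref{secALG}, and let $A_0\subseteq\widetilde\Lambda$ be the algebra of Theorem \ref{algebra} for $d=e+1$. It has dimension $e+1$ and positive depth. The ring $N=R/(x)=k[a]_{(a)}$ is regular of dimension $\dim R-1$. So the Auslander-Buchsbaum formula gives $\pd_RA_0\leq\depth N$.

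The supports of $A_0$ and $N$ meet only at $\m$. Hence $B=A_0\otimes_RN$ is artinian, and the modules $\Tor_i^R(A_0,N)$ have finite length. Applying (Ac) to a minimal free resolution of $A_0$ tensored with $N$, we see that they vanish for $i>0$. By (BC),
\[\HH_n(A_0,B,k)=\HH_n(R,N,k)\qquad\text{for all }n.\]

Both $R$ and $N$ are quotients of $k[x,a]_{(x,a)}$ by regular sequences. By (JZ), (RS) and (1DG), the right-hand side vanishes for $n\geq3$. For $n=2$ and $n=1$ it is, respectively, the kernel and the cokernel of
\[(a_1x,\dots,a_hx)\otimes k\to(x_0,\dots,x_h)\otimes k,\]
which is the zero map. Thus $A_0\to B$ is \emph{qci} and satisfies (iii). By (K), $\depth A_0=1$.

We now replace $A_0$ by a domain with the same completion. Say $\widetilde\Lambda$ has $m$ factors and $\m^n\widetilde\Lambda\subseteq A_0$, with $n\geq1$. Let $\mathfrak r$ be the ideal of $m$ distinct closed points in $D=k[z_0,\dots,z_e]$. The $\mathfrak r$-adic completion $\widehat D$ is a product of $m$ power series rings, and we identify it with the completion of $\widetilde\Lambda$. In particular, $D/\mathfrak r^n=\widetilde\Lambda/\m^n\widetilde\Lambda$.

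Let $C\subseteq D$ be the preimage of the local ring $A_0/\m^n\widetilde\Lambda$. It has finite codimension in $D$, so it is a finitely generated $k$-algebra by the Artin-Tate lemma. Let $A$ be its localization at the unique maximal ideal containing $\mathfrak r^n$. By exactness of completion, both $\widehat A$ and $\widehat{A_0}$ are the preimage of $A_0/\m^n\widetilde\Lambda$ in $\widehat D$.

Being artinian, $B$ is a quotient of $\widehat{A_0}=\widehat A$, and hence of $A$. By (C), the map $A\to B$ has the required properties.
\end{proof}

For $e\geq1$, the kernel of $f$ has grade $1$ and height $\dim A-\dim B=e+1$. This disproves \cite[Conjecture 4.2]{AHS}. The grade can also be prescribed.

\begin{cor}\label{grade}
For all integers $h>e\geq0$ and $g\geq0$ there is a surjective qci homomorphism $f\colon A\to B$ with $B$ artinian, $\hh(f)=h$, $\depth A=g$ and $\dim A=g+e$. If $g\geq1$, then $A$ can be taken to be a domain.
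\end{cor}

\begin{proof}
Suppose that a regular sequence $t$ is part of a minimal generating set of $I=\ker(A\to B)$. Then (JZ), (RS) and (1DG) give $\HH_n(A,B,k)=\HH_n(A/(t),B,k)$ for $n\geq2$. Start from Theorem \ref{main}. For $g=0$, divide $A$ by a minimal generator of $I$. For $g\geq1$, adjoin $g-1$ variables, localize at the origin, and map them to zero in $B$.
\end{proof}

\begin{cor}\label{gdim}
For every $e\geq1$ there is a local ring of dimension $e$ with a nonzero totally reflexive module of finite length. There is also a local domain of Cohen-Macaulay defect $e$ with nonzero modules of finite length $M$ and $M'$ such that $M$ has finite G-dimension and $M'$ has finite Gorenstein injective dimension.
\end{cor}

\begin{proof}
In Corollary \ref{grade} we have $\mathbf R\!\Hom_A(B,A)\simeq B[-g]$ by (K), so $B$ has G-dimension $g$ over $A$. Take $g=0$ for the first assertion, and $g=1$ and $M=B$ for the second. The Matlis dual $M'$ of $B$ has finite Gorenstein injective dimension; see the discussion preceding \cite[Question 3.26]{CFH}.
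\end{proof}

\begin{rem}
By a theorem of Heitmann \cite{He}, a complete local ring of depth at least $2$ containing a field is the completion of a local unique factorization domain. Applying this to Corollary \ref{grade} with $g=2$, and using (C), we obtain counterexamples in which $A$ is factorial. These rings need not be excellent. We do not know whether there is a counterexample with $A$ both normal and excellent.
\end{rem}

We close by placing our results in the diagram of \cite[Proposition 4.6]{AM}, to which we refer for the \emph{rci} class.

\begin{prop}\label{chain}
For local homomorphisms of noetherian local rings,
\[ ci\strict rci\;\Rightarrow\; fci\strict mci\strict qci. \]
The classes rci, fci and mci are ci-adequate, whereas ci and qci are not.
\end{prop}

\begin{proof}
The relations among \emph{ci}, \emph{rci} and \emph{fci} are in \cite[Proposition 4.6]{AM}, whose proof also exhibits an \emph{mci} map which is not \emph{fci}. The assertions on adequacy of \emph{ci}, \emph{rci} and \emph{mci} are proved in \cite{AM} as well. Theorem \ref{fcimci} gives \emph{fci} $\Rightarrow$ \emph{mci}, and with it the adequacy of \emph{fci}. For $e\geq1$, the map in Theorem \ref{main} is \emph{qci} but not \emph{mci}, and its target is Cohen-Macaulay while its source is not.
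\end{proof}

The only implication left undecided is whether every \emph{fci} homomorphism is \emph{rci}.

\end{document}
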